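# The support genus of a contact 3-manifold is at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed contact 3-manifold is supported by an open book whose page has genus at most three. This answers Problem 3.45(b) of the K3 problem list in the negative. We also show that every Legendrian knot lies on a page of genus at most three, and that every compact Stein surface admits a positive allowable Lefschetz fibration of fibre genus at most four. The proof applies plumbing and Lagrangian surgery to a moving graph.

## 1. Introduction

Contact 3-manifolds are closed and connected, with positive cooriented contact structures. The *support genus* sg(Y,ξ) is the least genus of a page of an open book supporting ξ [EO]. Etnyre [E1] proved that overtwisted structures have support genus zero and that some tight ones do not. Problem 3.45 of [K3] asks (a) whether the support genus can exceed one, and (b) whether it can be arbitrarily large.

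**Previous results.** The known general upper bounds, due to Arikan [Ar] and Avdek [Av], grow with the complexity of a surgery diagram. Uniform bounds were known for particular families:

- Unit cotangent bundles of oriented surfaces have support genus at most one [M, Oz].
- Orbegozo Rodriguez and Stenhede [OS] proved that the support genus of a connected sum is at most the maximum of those of the summands.
- Stenhede [St] proved the bound one for a class of Seifert manifolds, including the open books with connected binding whose monodromy is a positive power of the boundary twist.

The last two results eliminate the two families of candidates proposed in [K3], but leave both parts of the problem open.

For a Legendrian knot L, the support genus sg(L) is the least genus of a page of a supporting open book containing L [On1]. Onaran asked whether it can be arbitrarily large [On2, Question 3.6].

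Every compact Stein surface admits a positive allowable Lefschetz fibration over the disc, or *PALF* [LP, AO, AA]. The fibre genus in the known constructions again depends on the input. For example, Tanaka [T] obtains genus at most (n−1)/2 for the Stein trace of a knot of grid number n.

**New results.**

**Theorem A.** Every contact 3-manifold has support genus at most 3.

**Theorem B.** Every Legendrian knot in every contact 3-manifold has support genus at most 3.

**Theorem C.** Every compact connected Stein surface admits a PALF whose fibre has genus at most 4 and whose boundary open book supports the induced contact structure.

Theorem A settles Problem 3.45(b), and Theorem B settles Onaran's question. We do not settle Problem 3.45(a): the largest value of the support genus is 1, 2 or 3, and we do not determine which.

**Method.** Johns [J, §2] models the complexification of a Morse function by recording its successive level sets in a single fibre. At a critical point he plumbs on the disc cotangent bundle of a sphere, whose zero section is a new vanishing cycle. The next level set is the Lagrangian surgery of the previous one with that cycle. For a surface of arbitrarily large genus, the resulting fibre can have genus one [Oz].

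We use a similar step to record the successive positions of a graph, namely the spine of a given page. The graph is drawn, with crossings, on a fixed closed surface F. To move an edge we plumb on an annulus and replace the edge by its surgery with the new vanishing cycle. Our surgery is at one point, where Johns uses two, so it is a Dehn twist.

Only the top and bottom edges of the drawing can be moved, in opposite directions. Whenever part of the graph is embedded and at the bottom, the Dehn twists supported on that part can be transferred to F (§3). On a surface of genus three there is a periodic motion that brings every part of the graph to the bottom in turn (§4). The motion stores many one-holed tori in a single torus, as the Murasugi sums of [OS] also do.

## 2. Words

Surfaces are oriented, τ_γ is the right-handed Dehn twist about γ, and maps compose from right to left.

Let P be a compact connected surface with boundary. A *word* on P is a finite sequence of letters τ_γ^n, where n ∈ {1, −1, 0} and γ is a homologically nontrivial simple closed curve, taken up to isotopy. A letter with exponent 0 is a *marker*: it represents the identity but remembers its curve. A word is *positive* if all its exponents are 1.

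Let ∼ be the equivalence relation generated by the following operations.

- **(H)** Replace τ_c τ_γ^n by τ_{τ_c(γ)}^n τ_c. In particular, τ_c commutes with letters whose curves are disjoint from c.
- **(C)** Permute the word cyclically, or apply an orientation-preserving diffeomorphism to the surface and all the curves.
- **(S)** Attach a 1-handle and insert a letter τ_c anywhere in the word, where c crosses the cocore of the new handle once.

After a conjugation, (S) is an ordinary positive stabilization. We use three standard facts.

**(F1)** The product of the letters is the monodromy of an open book, and so determines a contact 3-manifold. Every contact 3-manifold arises in this way. Conjugation and positive stabilization preserve its contactomorphism type [Gi, E2]. Hence equivalent words give contactomorphic manifolds.

**(F2)** A homologically nontrivial curve K on a page determines a Legendrian knot by Legendrian realization. Every Legendrian knot arises in this way, and positive stabilization of the open book preserves the knot [E2, On1]. To a word φ₁ τ_K^0 φ₂ with one marker, associate the knot K in the open book with monodromy φ₂φ₁. Operations (H) and (C) change this pair only by simultaneous conjugation. Hence equivalent words give contactomorphic pairs (manifold, knot).

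**(F3)** A positive word defines a PALF. Every compact connected Stein surface has a PALF whose boundary open book supports the induced contact structure [AA, Theorem 1.1]. Operations (H), (C) and (S) on positive words preserve the total space, since they are handle slides, changes of identification, and the addition of a cancelling pair [GS, §8.2]. They preserve the boundary contact structure as in (F1).

The following lemma is the surgery step.

**Lemma 1.** Let an annulus A in a surface consist of two half-discs H, H′ and two disjoint strips L, R, each joining the diameter of H to the diameter of H′. Suppose that R is to the right of L both as seen looking out from H and as seen looking out from H′. Let c be the core of A.

Suppose a curve γ meets A only in parallel strands running from the round side of H, through L, to the round side of H′. Then τ_c(γ) is obtained by moving these strands from L to R. Conversely, τ_c⁻¹ moves such strands from R to L.

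*Proof.* The round side of H lies on the same boundary circle of A as the left edge of L as seen from H. The round side of H′ lies on the same circle as the left edge of L as seen from H′, which is the other edge of L. So the two round sides lie on different boundary circles.

A strand through L and a strand through R with the same endpoints are therefore spanning arcs of A. Their interiors are disjoint, their union is isotopic to c, and the second leaves to the right of the first. Thus the second is the image of the first under τ_c. Parallel strands can be treated as one ribbon. ∎

## 3. Drawings of a page

### 3.1. Definitions

Let Σ be a ribbon surface, made of discs D_v and bands B_e indexed by the vertices and edges of a connected graph Γ without loops. For a connected subgraph Γ₀, write Σ(Γ₀) for the union of its discs and bands. Left and right on ∂D_v are always as seen from inside the disc, so right means clockwise.

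Immediately to the left of each foot of each band, choose a short interval of ∂D_v ∩ ∂Σ, called a *port*. Choose also a half-disc in D_v, called a *porch*, whose diameter contains that foot and its port. The porches are pairwise disjoint.

A *drawing* of Γ on a closed surface F consists of:

- disjoint orientation-preserving embeddings of the discs D_v in F;
- for each edge e, an embedded arc α_e in F that joins the two ports of e and otherwise misses the discs;
- a linear order on the edges, from *top* to *bottom*.

Arcs of different edges may cross. An edge is *free* if its arc is disjoint from all the others. A connected subgraph is *free* if all its edges are free. It is *exposed* if its edges come last in the order and their arcs are pairwise disjoint.

Let α and α′ be two possible arcs for the same edge. We say that α′ is *to the right of* α, and α is *to the left of* α′, if they are disjoint and, in both ports, the endpoint of α′ is to the right of the endpoint of α.

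There are three *moves* on drawings.

- **(M0)** Exchange two consecutive edges whose arcs are disjoint.
- **(M1)** Replace the top arc by an arc to its left.
- **(M2)** Replace the bottom arc by an arc to its right.

In (M1) and (M2), the new arc may cross the arcs of other edges. By (M0), a free edge can be put anywhere in the order.

### 3.2. The word of a drawing

Fix a finite sequence of moves. After a small perturbation, all the arcs that ever occur have distinct endpoints and meet transversely, without triple points. An arc that is reintroduced later counts as a new arc. The perturbation preserves disjointness and the relations left and right.

At each stage, let S ⊂ F be the union of the discs and of thin strips along all arcs used so far, *including those already replaced*. This is a connected subsurface of F. Attach the bands B_e to it abstractly, along their original feet, to obtain

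P = S ∪ ⋃_e B_e.

Thus P contains both S and Σ, and these meet in the discs.

Let c_e ⊂ P be the curve formed by the current arc α_e and the core of B_e, joined inside the two porches of e. If the edges from top to bottom are e₁, …, e_m, put

W = τ_{c_{e₁}} ⋯ τ_{c_{e_m}}.

Edges with disjoint arcs have disjoint curves c_e.

Suppose the arcs of Γ₀ are pairwise disjoint, and let W₀ be the product of their twists τ_{c_e}. Let r: Σ → P be the embedding that carries each band B_e of Γ₀ to the strip along α_e, and is the identity outside these bands and their porches. Then r(Σ(Γ₀)) ⊂ S. Each B_e is to the right of the strip along α_e at both ends, so Lemma 1 gives

W₀⁻¹(γ) = r(γ) for every curve γ ⊂ Σ.  (1)

Below, ψ always denotes a word whose curves lie in Σ, and χ a word whose curves lie in S.

**Proposition 2.**

(a) At the first stage, (Σ, ψ) ∼ (P, ψWχ) for some positive word χ.

(b) If a move changes P, W to P′, W′, then (P, ψWχ) ∼ (P′, ψW′χ′), where χ′ is obtained from χ by adding positive letters.

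(c) If Γ₀ is exposed and γ ⊂ Σ(Γ₀), then ψ τ_γ^n W χ ∼ ψ W τ_{r(γ)}^n χ.

(d) If Γ₀ is free and g is a mapping class supported in Σ(Γ₀), then ψWχ ∼ g(ψ) W ĝ(χ) for some diffeomorphism ĝ of S. Here a diffeomorphism acts on a word by acting on each curve.

(e) At every stage, (P, Wχ) ∼ (S, χ).

If the initial word is positive, each of these equivalences passes only through positive words.

*Proof.* (a) List the edges so that each one after the first shares a vertex with an earlier one. Starting from Σ, attach their strips in this order, beginning each at such a shared vertex. The earlier strips cut a new strip into segments, and we attach these one at a time as 1-handles.

Consider a segment other than the last. Both its feet lie on the connected part of S already built, which consists of the earlier strips, the discs they meet, and the earlier segments. So some curve in the enlarged part of S crosses this segment once. Stabilize along it, putting its twist in χ.

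The curve c_e crosses the last segment once. Stabilize along c_e, putting its twist at its place in W.

(b) Move (M0) exchanges two commuting letters.

Suppose instead that the arc α of e is replaced by α′, so that c_e is replaced by c′_e. Attach all segments of the strip along α′ except the last as in (a), adding positive letters to χ. Let c be the curve formed by α and α′, joined inside small half-discs along the two ports. It is simple because α and α′ are disjoint. It lies in the new S and crosses the last segment once. We may therefore attach that segment and insert τ_c wherever we wish.

For (M2), write W = Uτ_{c_e}. Lemma 1 gives τ_c(c_e) = c′_e, so

ψ U τ_{c_e} χ ∼ ψ U τ_c τ_{c_e} χ ∼ ψ U τ_{c′_e} (τ_c χ).

For (M1), write W = τ_{c_e}U. Lemma 1 gives τ_c⁻¹(c_e) = c′_e. The curve c meets Σ only in a collar of ∂Σ, so τ_c commutes with every letter of ψ. Hence

ψ τ_{c_e} U χ ∼ ψ τ_{c_e} τ_c U χ ∼ τ_c ψ τ_{c′_e} U χ ∼ ψ τ_{c′_e} U (χ τ_c).

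The last step is a cyclic permutation.

(c) Write W = W₁W₀, where W₀ comes from Γ₀. We can choose γ to miss the bands and porches of all edges outside Γ₀. It is then disjoint from the curves of W₁. Move its letter past W₁, and then past W₀ using (H) and (1).

(d) Since Γ₀ is free, we can reorder W as W₀W₁. By (1),

ψ W₀ W₁ χ ∼ W₀ r(ψ) W₁ χ.

In the new word, each band B_e of Γ₀ is crossed once by c_e and by no other curve. Remove these bands and the letters of W₀ by destabilizing.

Choose g to be the identity on the porches of edges outside Γ₀. Put ĝ = r g r⁻¹, extended by the identity. Its support lies in S. Since Γ₀ is free, the support misses every curve of W₁. Applying ĝ to the whole word therefore gives r(g(ψ)) W₁ ĝ(χ). Now restore the bands and W₀, and reverse the first step.

(e) Each band B_e is crossed once by c_e and by no other curve of Wχ. Destabilize all the bands.

None of these steps introduces a letter with exponent other than 1. ∎

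## 4. A periodic motion

### 4.1. The graph

Fix an odd integer N ≥ 3. Define a ribbon graph Γ⁺ with vertices v_j and u_j for j ∈ ℤ/N. It has a *spine edge* s_j from v_j to v_{j+1}, and three edges e_j¹, e_j², e_j³ from v_j to u_j. The clockwise orders are

- at v_j: s_{j−1}, e_j¹, e_j², e_j³, s_j;
- at u_j: e_j¹, e_j², e_j³.

The three edges e_jⁱ form the *block* Θ_j. Its ribbon surface has Euler characteristic −1 and one boundary component, so it is a one-holed torus.

Let Γ be Γ⁺ with s_N deleted. Its ribbon surface Σ is a boundary connected sum of N one-holed tori, so it has genus N and connected boundary. Put

Γ_j = Θ_j ∪ s_j ∪ Θ_{j+1}.

**Proposition 3.**

(i) On the closed surface of genus 3, there is a drawing of Γ and an infinite sequence of moves during which each of Γ₁, …, Γ_{N−1} is exposed infinitely often.

(ii) On the closed surface of genus 4, the same holds with "free" in place of "exposed".

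We construct the motions for Γ⁺. Deleting s_N and omitting the moves that involve it then gives the proposition.

### 4.2. Drawing a block

The surface F will be a torus with some discs replaced by one-holed tori, which we call *stations*.

Place D_{v_j} and D_{u_j} in a very small disc of the torus, the *box* at v_j, with D_{u_j} directly above D_{v_j}. The three block ports of each disc are on its upper side, numbered 1, 2, 3 from left to right. On D_{v_j}, the port of s_{j−1} is at the lower left and the port of s_j is on the right. Mark a left point and a right point in each block port.

To draw Θ_j, run six parallel strands from its ports along a path, called its *tail*, to a station. Inside the box we use one of two forms.

- **Right form.** The strands start at the right points and head up and to the right. Those from D_{v_j} pass to the right of D_{u_j}.
- **Left form.** The strands start at the left points and head up and to the left. Those from D_{v_j} pass to the left of D_{u_j}.

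In either form the labels across the six strands read 1, 2, 3, 1, 2, 3. A one-holed torus contains three disjoint arcs with this pattern of endpoints, for instance those of slopes 0, 1 and ∞. Use such arcs in the station to join equal labels. The three arcs of the block are then pairwise disjoint. Different blocks may use the same station and cross there arbitrarily.

Consider a left form and a right form of the same block, with different stations and with tails that are disjoint outside the box. For i ≤ k, the left arc of eⁱ is disjoint from the right arc of eᵏ, because at both discs it starts further left and heads left. This gives two composite moves.

- **Pull.** If the block is at the top and in right form, change it to left form by applying (M1) to e¹, e², e³ in turn.
- **Push.** If the block is at the bottom and in left form, change it to right form by applying (M2) to e³, e², e¹ in turn.

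The three arcs are pairwise disjoint at every intermediate stage. So (M0) can bring the required one to the top or bottom each time.

### 4.3. The standard drawings

Use the torus ℝ²/(ℤ × Nℤ), with coordinates (x,y), and let ε = 1/(10N). Put the box of v_j at (0,j). The boxes and the widths of the six-strand cables are much smaller than ε, so we describe them as points and paths. Draw the spine edges as

s_j = {(t, j+t) : 0 ≤ t ≤ 1}.

Their union is the embedded circle y − x ∈ ℤ.

For an integer p, define:

- the rectangle T_p = [ε/4, 1/10] × [p + 1/2, p + 3/5];
- a very small disc Z_p centred at (−1/10, p + 7/10), and the straight segment z_p from v_p to it;
- for p − N < j ≤ p, the segment w_{j,p} = {(ε(y−j), y) : j ≤ y ≤ p + 1/2}, from v_j to the lower side of T_p.

The following properties are read off from the coordinates.

1. The segments w_{j,p} are pairwise disjoint and lie in the strip 0 ≤ x ≤ 1/10. Together with T_p, they miss all heights y ∈ (p + 3/5, p + 1) modulo N.
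2. Apart from its initial point, w_{j,p} meets exactly the spine edges s_{j+1}, …, s_p.
3. T_p and Z_p miss the spine. Apart from its initial point, z_p misses the spine and the strip 0 ≤ x ≤ 1/10.

Put a station T at T_p and a station Z at Z_p. The resulting surface has genus three.

The *standard drawing* 𝒟_p has every block Θ_j, for p − N < j ≤ p, in right form with tail w_{j,p} and station T. The station Z is empty. The order from top to bottom is

Θ_p, s_p, Θ_{p−1}, s_{p−1}, …, Θ_{p−N+1}, s_{p−N+1}.

We impose no condition on how different blocks cross inside T.

We will also slide stations by isotopies of the torus that fix the boxes. Such a slide only changes the identification of F with the model. The moves are invariant under these changes of identification.

### 4.4. Proof of Proposition 3(i)

We pass from 𝒟_p to 𝒟_{p−1} in six steps.

**Step 1. Pull Θ_p into Z, with tail z_p.** This is allowed because Θ_p is at the top. By property 3 it is now free. Put it at the bottom.

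**Step 2. Replace s_p by the vertical segment {0} × [p, p+1].** The edge s_p is now at the top, and the new arc is disjoint from the old one. At v_p the outgoing direction turns from (1,1) to (0,1). At v_{p+1} it turns from (−1,−1) to (0,−1). Both turns are to the left, so this is a move (M1).

In the box at v_p, the new arc passes to the right of Θ_p, which is in left form. It meets no other tail or spine edge. So s_p is free, and we put it at the bottom.

**Step 3. Slide T down from T_p to T_{p−1}.** Shorten each remaining tail w_{j,p} to w_{j,p−1} as T moves. Nothing is in the way, since the only other arc that crossed this region was the old arc of s_p.

**Step 4. Return s_p to its original diagonal position.** This reverses the replacement in Step 2, and s_p is at the bottom, so it is a move (M2).

The tails ending at T are now w_{j,p−1} for p − N < j ≤ p − 1. By property 2, none of them crosses s_p or s_{p+1} = s_{p−N+1}. Thus Θ_p, s_p and s_{p+1} are all free. The order ends with

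…, Θ_{p+1}, s_{p+1}, Θ_p, s_p.

Move s_{p+1} above Θ_{p+1}. **At this moment Γ_p is exposed.** Then move s_{p+1} back.

**Step 5. Push Θ_p into T, with tail w_{p−N,p−1}.** This tail starts at v_{p−N} = v_p and runs almost once around the torus vertically. It is disjoint from z_p outside the box. To perform the push, first move the free edge s_p above Θ_p. By property 2, s_p is still free afterwards, so we can return it to the bottom.

**Step 6. Slide the empty station Z from Z_p to Z_{p−1}.** Move it along the line y − x = p + 4/5 by the vector (−1,−1). This path misses the spine. It crosses the strip 0 ≤ x ≤ 1/10, taken modulo 1, at heights between p − 1/5 and p − 1/10. By property 1 applied to p − 1, it misses T and all the tails.

The arcs, the stations and the order are now those of 𝒟_{p−1}. Repeating the six steps exposes every Γ_j infinitely often. ∎

### 4.5. Proof of Proposition 3(ii)

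Let λ be the closed curve y − x ≡ 4/5 modulo 1, along which Z travels. Add another empty station Z′ on λ, just ahead of Z in the direction (−1,−1). The surface now has genus four. Starting from 𝒟_p, proceed as follows.

1. Perform Steps 1–4 at p. Leave Θ_p in Z.
2. Slide Z′ along λ to Z_{p−1}, as in Step 6.
3. Perform Steps 1–4 at p − 1, using Z′. The only difference from before is that Θ_p is in Z rather than T. Its tail z_p meets none of the arcs or regions used in these steps.

The station T is now at T_{p−2}, and **Γ_{p−1} = Θ_{p−1} ∪ s_{p−1} ∪ Θ_p is free.** The edge s_p is also free. Continue as follows.

4. Push Θ_p into T with tail w_{p−N,p−2}, temporarily moving the free edges below it out of the way in the order.
5. Slide the empty station Z along λ until it is just behind Z′.
6. Push Θ_{p−1} into T with tail w_{p−1−N,p−2}, as in Step 5.
7. Slide both empty stations along λ until Z is at Z_{p−2}, with Z′ just ahead.

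The slide in item 5 crosses the strip at heights in [p − 1/5, p − 1/10]. At that time T and its tails occupy only heights in [p − N, p − 7/5] modulo N, so the path is clear. The slide in item 7 is clear by property 1 applied to p − 2.

We have reached 𝒟_{p−2}. Since N is odd, repetition makes every Γ_j free infinitely often. ∎

## 5. Proofs of the theorems

Any page can be positively stabilized until it has connected boundary and odd genus N ≥ 3. So we may always start from a word on the surface Σ of §4.1.

The mapping class group of Σ, relative to its boundary, is generated by twists about nonseparating curves that each lie in some Σ(Γ_j). To see this, choose curves a_j, b_j meeting once in Σ(Θ_j). Their complement in Σ(Θ_j) is a collar. We can therefore join the adjacent spine bands to opposite sides of a_j by disjoint arcs missing b_j. Let m_j ⊂ Σ(Γ_j) be the resulting band sum of a_j and a_{j+1}. The chain

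a₁, b₁, m₁, b₂, …, m_{N−1}, b_N,

together with a₂, is the Humphries generating system for a surface with one boundary component [FM, §4.4].

**Proof of Theorem A.** By (F1), the contact manifold is represented by a word ψ on Σ in these generators and their inverses. Take the motion of Proposition 3(i). A sufficiently long finite part of it exposes the subgraphs supporting the letters of ψ in succession, from the last letter to the first.

By Proposition 2(a), (Σ, ψ) ∼ (P, ψWχ). Follow the motion using Proposition 2(b). Whenever a subgraph supporting the last remaining letter of ψ is exposed, transfer that letter to χ by Proposition 2(c).

At the end ψ is empty, and Proposition 2(e) gives an equivalent word (S, χ). Since S is a subsurface of a closed surface of genus three, its genus is at most three. By (F1), this open book supports the given contact manifold. ∎

**Proof of Theorem B.** By (F2), represent the knot by a homologically nontrivial curve K on Σ. Since ∂Σ is connected, K is nonseparating, and after a diffeomorphism we may assume K = a₁.

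Write the monodromy as a word ψ in the generators, and apply the preceding proof to ψτ_K^0. Proposition 2(c) transfers the marker like any other letter. The result is an equivalent word with one marker on a surface of genus at most three. By (F2), the marked curve represents the given Legendrian knot. ∎

**Proof of Theorem C.** By (F3), represent the Stein surface by a positive word ψ on Σ. Its curves are nonseparating, but they need not lie in the subsurfaces Σ(Γ_j). Use the motion of Proposition 3(ii), beginning with Proposition 2(a) and following the moves with Proposition 2(b).

Let τ_γ be the last letter of ψ. Choose a mapping class g with g(γ) = a₁, and write it as a product of the generators and their inverses. Apply these factors to ψ one at a time by Proposition 2(d), waiting each time until the relevant Γ_j is free. This preserves the length of ψ and turns its last letter into τ_{a₁}.

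When Γ₁ is next free, expose it by moves (M0), transfer this letter by Proposition 2(c), and restore the order. The word ψ is now shorter by one letter. Repeating the procedure empties ψ after finitely many moves.

Proposition 2(e) then gives a word (S, χ), with S a subsurface of the closed surface of genus four. Every word in this chain of equivalences is positive. By (F3), (S, χ) is the required PALF. ∎

## References

[AA] S. Akbulut, M. F. Arikan, *A note on Lefschetz fibrations on compact Stein 4-manifolds*, arXiv:1007.3643.

[AO] S. Akbulut, B. Ozbagci, *Lefschetz fibrations on compact Stein surfaces*, Geom. Topol. 5 (2001), 319–334.

[Ar] M. F. Arikan, *On the support genus of a contact structure*, arXiv:0704.1670.

[Av] R. Avdek, *Contact surgery and supporting open books*, arXiv:1105.4003.

[E1] J. Etnyre, *Planar open book decompositions and contact structures*, Int. Math. Res. Not. (2004).

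[E2] J. Etnyre, *Lectures on open book decompositions and contact structures*, arXiv:math/0409402.

[EO] J. Etnyre, B. Ozbagci, *Invariants of contact structures from open books*, Trans. Amer. Math. Soc. 360 (2008).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[Gi] E. Giroux, *Géométrie de contact: de la dimension trois vers les dimensions supérieures*, Proc. ICM 2002, Vol. II.

[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[J] J. Johns, *Complexifications of Morse functions and the directed Donaldson–Fukaya category*, arXiv:0808.0262.

[K3] R. İ. Baykur, R. Kirby, D. Ruberman (eds.), *K3: A New Problem List in Low-Dimensional Topology*, Math. Surveys Monogr. 295, 2026.

[LP] A. Loi, R. Piergallini, *Compact Stein surfaces with boundary as branched covers of B⁴*, Invent. Math. 143 (2001).

[M] P. Massot, *Two remarks on the support genus question*, note, 2012.

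[On1] S. Onaran, *Invariants of Legendrian knots from open book decompositions*, arXiv:0905.2238.

[On2] S. Onaran, *On the support genus of Legendrian knots*, arXiv:2005.04173.

[OS] M. Orbegozo Rodriguez, E. Stenhede, *The support genus does not increase under contact connected sum*, arXiv:2607.19892.

[Oz] B. Ozbagci, *Genus one Lefschetz fibrations on disk cotangent bundles of surfaces*, arXiv:1803.01649.

[St] E. Stenhede, *From the bundle of cooriented lines to unexpected genus-one open books on Seifert fibered contact manifolds*, arXiv:2612.11957.

[T] A. Tanaka, *A simple construction of Lefschetz fibrations on compact Stein surfaces*, arXiv:2512.06302.
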